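\documentclass[reqno]{article}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\renewcommand{\thefootnote}{}
\begin{document}

\title{On the Payne-P\'olya-Weinberger Conjecture for Sums of Lower Order Dirichlet Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\footnotetext{MSC 2020: 35P15; 58C40. Key Words: Payne-P\'olya-Weinberger Conjecture, Isoperimetric Inequality, Dirichlet Eigenvalues.}

\begin{abstract}
We prove that the disk maximizes $(\la_2+\la_3)/\la_1$ among bounded planar domains, as conjectured by Payne, P\'olya and Weinberger. In every dimension $n$, we show that the ball maximizes the product of the first $n$ normalized Dirichlet gaps. Both results strengthen the reciprocal gap inequality conjectured by Ashbaugh-Benguria and recently proved by Li-Tang-Zhang.
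\end{abstract}

\section{Introduction}

Consider a bounded domain $\Om\subset\R^n$, $n\ge2$, with no assumption on its boundary. The fixed membrane problem
\begin{equation}\label{mem}
-\Delta u=\la u\ \text{ in }\Om,\qquad u\in H_0^1(\Om),
\end{equation}
has eigenvalues $0<\la_1<\la_2\le\la_3\le\cdots$, listed with multiplicity. Write $j_{\nu,l}$ for the $l$th positive zero of the Bessel function $J_\nu$, and set
$$\alpha=j_{n/2-1,1},\qquad \beta=j_{n/2,1}.$$
The unit ball has $\la_1=\alpha^2$ and $\la_2=\cdots=\la_{n+1}=\beta^2$. The following problem goes back to the 1956 paper \cite{ppw}, which treats the planar case.

\medskip
{\bf Payne-P\'olya-Weinberger Conjecture.} {\it For every bounded domain in $\R^n$,}
\begin{gather}
\frac{\la_2}{\la_1}\le\frac{\beta^2}{\alpha^2},\label{ratio}\\
\frac{\la_2+\cdots+\la_{n+1}}{\la_1}\le n\,\frac{\beta^2}{\alpha^2}.\label{sum}
\end{gather}

Ashbaugh and Benguria established \eqref{ratio} in \cite{ab2,ab3}. Its analogue for $\la_{l+1}/\la_l$ was recently obtained by Song-Zhang \cite{sz} for $l=4$, and by Huang-Song-Zhou-Zou \cite{hszz} for all $l$ in the plane.

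The sum inequality \eqref{sum} has remained open in every dimension $n\geq2$. For $n=2$ its right side is $5.077\ldots$. The bound $6$ of \cite{ppw} was lowered to $3+\sqrt7$ by Brands \cite{b}, to $5.622$ by Hile-Protter \cite{hp}, to $(15+\sqrt{345})/6$ by Marcellini \cite{m}, and to $5.3507$ by Chen-Zheng \cite{cz}. The last is the best bound we know of. In general dimension the left side of \eqref{sum} is at most $n+4$ (see \cite{t,ab5}).

Ashbaugh and Benguria \cite{ab5} proposed an inequality lying between \eqref{ratio} and \eqref{sum}:
\begin{equation}\label{rec}
\frac{\la_1}{\la_2-\la_1}+\cdots+\frac{\la_1}{\la_{n+1}-\la_1}\ge\frac{n}{\beta^2/\alpha^2-1}.
\end{equation}
Wang and Xia \cite{wx} proved the version with $n-1$ terms, and Li, Tang and Zhang \cite{ltz} proved \eqref{rec} itself in 2026. The corresponding Neumann conjecture was settled by He, Li and Tang \cite{hlt}.

Our first result is the conjecture \eqref{sum} in its original planar form.

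\begin{theorem}\label{th1}
For every bounded domain $\Om\subset\R^2$,
\begin{equation}\label{main1}
\frac{\la_2+\la_3}{\la_1}\le 2\,\frac{j_{1,1}^2}{j_{0,1}^2}=5.077\ldots.
\end{equation}
Equality holds exactly when $\Om$ is a disk, up to a set of capacity zero.
\end{theorem}

Inequality \eqref{rec} bounds the harmonic mean of the gaps $\la_{i+1}-\la_1$, and \eqref{sum} bounds their arithmetic mean. In all dimensions we obtain the sharp bound for the geometric mean.

\begin{theorem}\label{th2}
For every bounded domain $\Om\subset\R^n$, $n\ge2$,
\begin{equation}\label{main2}
\prod_{i=1}^n\frac{\la_{i+1}-\la_1}{\la_1}\le\left(\frac{\beta^2}{\alpha^2}-1\right)^n.
\end{equation}
Equality holds exactly when $\Om$ is a ball, up to a set of capacity zero.
\end{theorem}

Theorem \ref{th2} implies \eqref{rec}, and hence the theorem of \cite{wx}. We do not prove \eqref{sum} for $n\ge3$; that case remains open.

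Our trial functions are built from the Bessel quotient of \cite{ab2}. The new point is to deform them anisotropically, by an amount dictated by the gaps of $\Om$. Rearrangement is replaced by a pointwise inequality for a vector field, in the spirit of the classical lower bounds of Barta, Hersch and Protter. In the undeformed case this step is essentially the remainder estimate of \cite{ltz} and the energy identity of \cite{sz}.

\section{A proof of Theorem 1.1}

We begin with facts which hold for all $n\ge2$ and serve in both proofs. Dilate $\Om$ so that $\la_1=\alpha^2$, and put
$$\gamma=\beta^2-\alpha^2,\qquad K=\frac{\gamma-n+1}{3}.$$
Let $u_1,u_2,\ldots$ be orthonormal eigenfunctions, extended by zero, with $u:=u_1>0$ in $\Om$. Testing \eqref{mem} with $\phi^2u$ gives, for locally Lipschitz $\phi$,
\begin{equation}\label{gs}
\int|\na(\phi u)|^2=\int(\alpha^2\phi^2+|\na\phi|^2)u^2.
\end{equation}

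Next we describe the eigenfunctions of the ball in the variable $z=r^2\in[0,1]$. We write $y=1-z$, and primes denote $d/dz$. With $\nu=n/2-1$, let
$$U=z^{-\nu/2}J_\nu(\alpha\sqrt z),\qquad V=c\,z^{-(\nu+1)/2}J_{\nu+1}(\beta\sqrt z),\qquad f=V/U,$$
where $c$ is chosen so that $f(1)=1$. Define
$$\ell=-\frac{U'}U,\qquad m=-\frac{2f'}f,\qquad k=1-zf^2,\qquad \om=\frac k{f^2}=\frac1{f^2}-z.$$
Bessel's equation reads $4zU''+2nU'+\alpha^2U=0$ and $4zV''+(2n+4)V'+\beta^2V=0$. Therefore
\begin{gather}
\frac{U''}U=\frac{2n\ell-\alpha^2}{4z}=\frac{n(\ell-\ell(0))}{2z},\label{Ueq}\\
4zf''+(2n+4-8z\ell)f'+(\gamma-4\ell)f=0.\label{feq}
\end{gather}
Since $\ell$ has a pole at $z=1$, \eqref{feq} forces $m(1)=1$.

As in \cite{ab3}, the product formula for Bessel functions gives
$$\ell=\frac1y+\sum_{l\ge2}\frac1{B_l-z},\qquad m=2\sum_{l\ge2}\left(\frac1{A_l-z}-\frac1{B_l-z}\right),$$
with $A_l=j_{\nu+1,l}^2/\beta^2$ and $B_l=j_{\nu,l}^2/\alpha^2$. Here $1<A_l<B_l$. Indeed, by Watson's formula \cite[\S15.6]{wa},
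$$\partial_\nu\log j_{\nu,l}=2\int_0^\infty K_0(2j_{\nu,l}\sinh t)e^{-2\nu t}dt,$$
and the Macdonald function $K_0$ is decreasing. It follows that
\begin{equation}\label{abs}
\ell-1/y,\quad m,\quad 1/f,\quad \om''\quad\text{have positive Taylor coefficients at }0,
\end{equation}
and their series converge beyond $z=1$. In particular $U''>0$ and $0<m<1$ on $[0,1)$. Moreover
\begin{equation}\label{der}
k'=-f^2(1-zm),\qquad \om'=m(\om+z)-1,
\end{equation}
so $k$ and $\om$ are positive and decreasing on $[0,1)$, with double zeros at $z=1$.

Put
\begin{gather}
\zeta=2\ell-\frac{k'}k=-\frac{(kU^2)'}{kU^2}>0,\notag\\
R=k(2\zeta'-\zeta^2)-\frac{k'^2}k-4ff'-4zf'^2+\gamma f^2.\label{Rdef}
\end{gather}
The first two terms of $R$ add up to $-4kU''/U-2k''+4\ell k'$. Inserting $k=1-zf^2$ and using \eqref{feq} and \eqref{Ueq}, we obtain
\begin{gather}
R=f^2\left(nm-4\om\frac{U''}U\right),\label{R}\\
n(kz^0\zeta-f^2)-\alpha^2k+zR=0.\label{ball}
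\end{gather}
As $z\to1$, \eqref{Rdef} tends to $\gamma+1-6k''(1)$, while \eqref{R} tends to $n$. Thus
\begin{equation}\label{K}
\frac K2=k''(1)=\om''(1)=1+m'(1),\qquad\text{and so } K>2.
\end{equation}

Finally, for a bounded continuous function $s$ on $[0,1)$, let
$$I[s](z)=\frac1{2k(z)U(z)^2}\int_z^1sU^2.$$
The map $I$ is linear and preserves order. We have $I[s]=O(y^{-1})$, $I[s]'=O(y^{-2})$, and
\begin{equation}\label{I}
2k\big(\zeta I[s]-I[s]'\big)=s,\qquad I[2k\zeta]=1,\qquad I[2k(\zeta^2-\zeta')]=\zeta.
\end{equation}

The first lemma combines Weinberger's choice of center \cite{w} with the choice of axes used in \cite{ab5,wx}. Our functions are not radial, so the two choices must be made simultaneously.

\begin{lemma}\label{top}
Let $F_1,\ldots,F_n$ be positive continuous functions on $\R^n$, even in each variable. There are Cartesian coordinates $x$ in which
$$\int_\Om x_iF_i(x)\,u_1u_j\,dx=0,\qquad 1\le j\le i\le n.$$
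\end{lemma}

{\it Proof.} Given an origin $p$ and an orthonormal frame $v_1,\ldots,v_n$, denote these integrals by $\Theta_{ij}$. Reversing $v_l$ changes the sign of the $\Theta_{lj}$ and leaves the other integrals unchanged. So $\Theta$ is a section of a vector bundle of rank $n(n+1)/2$ over the manifold $\R^n\times(O(n)/\{\pm1\}^n)$, which has the same dimension. The number of zeros of a transverse section, counted modulo $2$, is invariant under homotopies whose zeros stay in a compact set.

Deform each $F_i$ linearly to $1$. If $\Theta_{i1}=0$, then the hyperplane $x_i=0$ meets the convex hull of $\Om$. Hence $p$ stays bounded on the zero set.

When all $F_i=1$, we have $\Theta_{i1}=\langle p_0-p,v_i\rangle$ and $\Theta_{ij}=\langle w_j,v_i\rangle$ for $j\ge2$, with fixed vectors $p_0,w_2,\ldots,w_n$. Deform $w_j$ linearly to the $(j-1)$th standard basis vector. The only zero is now $p=p_0$ with the standard frame, up to signs. It is nondegenerate, because the entries on one side of the diagonal are local coordinates on $O(n)$ at the identity. So the count is odd, and the original section has a zero. \hfill$\Box$

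\medskip
For numbers $a_i\ge0$, not all zero, we now regard $z$ as the function $z=\sum a_ix_i^2$, and put $E=\{z<1\}$. We consider data of the following kind.
\begin{itemize}
\item Each $\psi_i$, $1\le i\le n$, is either zero or of the form $x_iF_i$, with $F_i$ locally Lipschitz and as in Lemma \ref{top}.
\item $h$ is locally Lipschitz and vanishes outside $E$.
\item $Z$ is a locally Lipschitz vector field in $E$. After extension by zero, $hZ$ is locally bounded and $h^2Z$ is locally Lipschitz on $\R^n$.
\item $\gamma_i\le\la_{i+1}-\la_1$ whenever $\psi_i\not\equiv0$.
\end{itemize}
Define
$$P=h^2(\dv Z-|Z|^2-\alpha^2)-|\na h|^2+\sum_{i=1}^n\big(\gamma_i\psi_i^2-|\na\psi_i|^2\big),$$
where the terms containing $h$ are zero outside $E$.

\begin{lemma}\label{comp}
Suppose that $P\ge0$ a.e.\ in $E$ and $P>0$ a.e.\ outside $E$. Then $P$ vanishes on a set of positive measure. If moreover $z=|x|^2$, $h=\sqrt k$ and $Z=\zeta x$, then $\Om$ is a unit ball up to a set of capacity zero.
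\end{lemma}

{\it Proof.} Take the coordinates of Lemma \ref{top}. Then $\psi_iu$ is orthogonal to $u_1,\ldots,u_i$. The variational principle and \eqref{gs} give
$$\int(\gamma_i\psi_i^2-|\na\psi_i|^2)u^2\le0.$$
The field $u^2h^2Z$ is in $W^{1,1}$ and has compact support, so its divergence integrates to zero. Using this and \eqref{gs},
$$\int_E|\na(hu)+huZ|^2=\int_E\big(\alpha^2h^2+|\na h|^2-h^2(\dv Z-|Z|^2)\big)u^2.$$
Consequently
$$\int_\Om Pu^2+\int_E|\na(hu)+huZ|^2\le0.$$
Thus $P=0$ a.e.\ in $\Om$, $u=0$ a.e.\ outside $E$, and $\na(hu)+huZ=0$ in $E$.

In the last case of the lemma, $Z=-\na\log(hU)$. So $u$ is a positive multiple of $U(|x|^2)$ in the unit ball $E$, and $\Om\subset E$. A function in $H^1_0(\Om)$ vanishes quasi-everywhere outside $\Om$, hence $E\setminus\Om$ has capacity zero. \hfill$\Box$

\medskip
In both applications $Z_i=x_i\zeta_i(z)$, with $\zeta_i=O(y^{-1})$ and $\zeta_i'=O(y^{-2})$, and $h$ vanishes to first order on $\partial E$. The conditions on $Z$ are therefore met. Note also that removing a set of capacity zero from a ball does not change its spectrum.

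For the rest of this section $n=2$. The only numerical inputs are the tabulated values
$$\alpha=2.404825\ldots,\qquad \beta=3.831705\ldots,$$
$$J_1(\alpha)=0.519147\ldots,\qquad J_0(\beta)=-0.402759\ldots.$$
Together with \eqref{K} and the power series of $J_0$ and $J_1$, they give
\begin{gather*}
\gamma=8.8987\ldots,\qquad f(0)=\frac{\alpha J_1(\alpha)}{2|J_0(\beta)|}=1.5498\ldots,\qquad m(0)=\frac{\beta^2}4-\frac{\alpha^2}2=0.778\ldots,\\
m'(0)=\frac{\beta^4}{96}-\frac{\alpha^4}{16}=0.1550\ldots,\qquad m'(1)=\frac{\gamma-7}6=0.3164\ldots.
\end{gather*}

\begin{lemma}\label{est}
Let $n=2$, and put
$$s=R-\frac{f^2}2-\frac{\gamma f}{10}+\frac{f'}5,\qquad \delta=I[s].$$
Then on $[0,1)$ we have
\begin{gather}
1+0.5y\le f\le1+0.55y,\qquad 0.416y^2\le k\le \tfrac14y^2(3+y),\label{fk}\\
k\zeta\le y(3.05+2.36y),\label{kz}\\
\delta\ge-0.31,\qquad k\delta\le0.09y.\label{del}
\end{gather}
\end{lemma}

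{\it Proof.} By \eqref{abs}, the functions $m$, $m'$ and $1/f$ are convex. Hence
$$m\ge0.778+0.155z,\qquad m'\le0.156+0.161z,\qquad 1/f\le0.646+0.354z.$$
The function $\om/y^2=\int_0^1\tau\,\om''(z+\tau y)\,d\tau$ is increasing and convex. Its end values are $f(0)^{-2}=0.416\ldots$ and $K/4=0.658\ldots$, so
$$0.416y^2\le\om\le(0.417+0.242z)y^2.$$
Likewise $\ell-1/y$ is increasing and convex, with end values $\alpha^2/4-1=0.4457\ldots$ and $-U''(1)/(2U'(1))=1/2$. With \eqref{Ueq} this gives
$$\frac1y+0.445\le\ell\le\frac1y+\frac12,\qquad \frac1y\le\frac{U''}U\le\frac1y+0.055.$$

The bounds on $m$ and $m'$ show that $4f''=(m^2-2m')f>0$. Since $f'(1)=-1/2$, we get $f'\le-1/2$ and the bounds on $f$ in \eqref{fk}. The bounds on $k$ follow from $\om\le k\le1-z(1+y/2)^2$. Next,
$$k\zeta=f(f+2zf')+2k\ell\le1.55y(1+0.55y)+\tfrac14y(3+y)(2+y),$$
which implies \eqref{kz}.

By \eqref{R} and \eqref{der},
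$$\frac s{f^2}=2m-4\om\frac{U''}U-\frac12-\frac{\gamma+m}{10f},\qquad \frac{k\zeta}{f^2}=1-zm+2\om\ell.$$
Therefore
\begin{align*}
\frac{s+0.62k\zeta}{f^2}&=m\Big(2-0.62z-\frac1{10f}\Big)+0.12-\frac\gamma{10f}-\om\Big(4\frac{U''}U-1.24\ell\Big)\\
&\ge(0.778+0.155z)(1.93-0.66z)+0.12-(0.575+0.315z)\\
&\qquad-y(0.417+0.242z)(2.76-0.33y)\\
&=0.03323-0.24169z+0.54351z^2+0.07986z^3.
\end{align*}
This is positive, as its quadratic part has negative discriminant. By \eqref{I}, $\delta\ge-0.31$.

In the other direction, $s\le f\,[f(1.5-1.66y)-0.96]$. Either the bracket is negative, or \eqref{fk} gives $s\le(1+0.55y)(0.54-0.83y)$. In both cases $s\le0.54$. Since $\ell>1/y$, the function $U/y$ is decreasing, so $\int_z^1U^2\le yU(z)^2/3$. Hence $k\delta\le0.09y$. \hfill$\Box$

\medskip
{\it Proof of Theorem \ref{th1}.} Assume that $\la_2+\la_3\ge2\beta^2$. It suffices to show that $\Om$ is a disk up to a set of capacity zero.

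We use \eqref{ratio} and the inequality $\la_3/\la_2\le\beta^2/\alpha^2$ of Ashbaugh-Benguria \cite{ab1}. The latter follows by applying \eqref{ratio} to two nodal domains of $u_2$. They give
$$\gamma\ge\la_2-\la_1\ge\frac{\alpha^2\gamma}{\alpha^2+\beta^2}>2.5.$$
For $0\le\ep\le7/9$ set $\ep_1=-\ep$, $\ep_2=\ep$, and
$$a_i=1+\ep_i,\qquad \gamma_i=\gamma a_i-\frac{\ep_i}2,\qquad c_i=-\frac{\ep_i}{20a_i}.$$
As $\ep$ runs from $0$ to $7/9$, $\gamma_1$ decreases from $\gamma$ to $2.36\ldots$. We fix $\ep$ so that $\gamma_1=\la_2-\la_1$. Then $\gamma_2=2\gamma-\gamma_1\le\la_3-\la_1$.

Let $z=a_1x_1^2+a_2x_2^2$, and extend $f$ by $1$ and $k$ by $0$ for $z\ge1$. We apply Lemma \ref{comp} with
$$\psi_i=\sqrt{a_i}\,x_i\,(f(z)+c_i),\qquad h=\sqrt{k(z)},\qquad Z_i=x_i\zeta_i(z),$$
where
$$\zeta_i=a_i\zeta+\frac{\ep_id_i}{20},\qquad d_i=20\delta+\frac{\ep_i(1+6z)}{20a_i}.$$
Outside $E$,
$$P=\sum_i\gamma_i(1+c_i)^2a_ix_i^2-\sum_ia_i(1+c_i)^2>2.3z-2.02>0.$$
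In $E$, direct differentiation gives
$$P=S_1+S_2-\alpha^2k+a_1x_1^2R_1+a_2x_2^2R_2,$$
where $S_i=k\zeta_i-a_i(f+c_i)^2$ and
$$R_i=k\Big(2\zeta_i'-\frac{\zeta_i^2}{a_i}\Big)-a_i\Big(\frac{k'^2}k+4(f+c_i)f'+4zf'^2\Big)+\gamma_i(f+c_i)^2.$$
We substitute $\zeta_i$, $c_i$ and $\gamma_i$, and use $k(1+6z)-1=z(6k-f^2)$. This yields
\begin{align*}
S_i&=a_i(k\zeta-f^2)+\ep_i\Big(k\delta+\frac f{10}\Big)+\frac{\ep^2}{400a_i}\,z(6k-f^2),\\
R_i&=R+\ep_i\big(s+2k(\delta'-\zeta\delta)\big)\\
&\qquad+\frac{\ep^2}{400a_i}\Big(20f+\frac{\gamma_i}{a_i}+12k-2(1+6z)k\zeta-kd_i^2\Big).
\end{align*}
The coefficient of $\ep_i$ in $R_i$ vanishes by \eqref{I}. Since $\ep_1+\ep_2=0$, identity \eqref{ball} leaves
\begin{equation}\label{PT}
P=\frac{\ep^2}{400}\,(x_1^2T_1+x_2^2T_2),
\end{equation}
where, with $N_i=a_i/a_1+a_i/a_2\in[1,9]$,
$$T_i=20f+\frac{\gamma_i}{a_i}+12k-2(1+6z)k\zeta+N_i(6k-f^2)-kd_i^2.$$

We claim that $T_i>0$. We have $-7/2\le\ep_i/a_i\le7/16$, and so $\gamma_i/a_i>8.6$. Also $1+6z=7-6y$. By \eqref{fk} and \eqref{kz},
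\begin{equation}\label{T}
T_i\ge28.6-32.7y+3.56y^2+28.32y^3+12k+N_i(6k-f^2)-kd_i^2.
\end{equation}
If $d_i\ge0$, then \eqref{fk} and \eqref{del} give
$$\sqrt k\,d_i\le\frac{1.8}{\sqrt{0.416}}+\frac7{320}\,y(7-6y)<2.84,\qquad\text{so}\quad kd_i^2<8.1.$$
If $d_i<0$, then \eqref{del} gives
$$d_i^2\le\big(6.2+0.175(7-6y)\big)^2\le55.2-14.5y.$$
The right side of \eqref{T} is affine in $N_i$, so it is enough to consider the values $N=1$ and $N=9$. We use $f^2\le1+1.1y+0.31y^2$. We use the lower bound for $k$ in \eqref{fk} in the first three cases below, and the upper bound in the last. The right side of \eqref{T} is then at least
$$\begin{array}{ll}
19.5-33.8y+3.25y^2+28.32y^3&(N=1,\ d_i\ge0),\\
11.5-42.6y+28.22y^2+28.32y^3&(N=9,\ d_i\ge0),\\
19.6-42.6y+5.26y^2+34.35y^3&(N=9,\ d_i<0),\\
2.67-21.085z+86.785z^2-44.395z^3+3.625z^4&(N=1,\ d_i<0).
\end{array}$$
Since $y^3\ge y^2-y/4$, the first three polynomials are bounded below by
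$$19.5-40.9y+31.5y^2,\qquad 11.5-49.7y+56.5y^2,\qquad 19.6-51.2y+39.6y^2.$$
The fourth is at least $2.67-21.1z+46z^2$ on $[0,1]$. All four quadratics have negative discriminant, which proves the claim.

If $\ep>0$, then \eqref{PT} shows that $P>0$ almost everywhere, contrary to Lemma \ref{comp}. Hence $\ep=0$. Now $z=|x|^2$, $Z=\zeta x$, and $P=0$ in $E$. By Lemma \ref{comp}, $\Om$ is a disk up to a set of capacity zero. This proves Theorem \ref{th1}. \hfill$\Box$

\section{A proof of Theorem 1.2}

We return to arbitrary $n\ge2$ and keep the normalization $\la_1=\alpha^2$. For $t\ge0$ let
$$\Gamma(t)=\gamma t+Kt^2(t-1)+(t-1)^2,\qquad \kappa=K/\gamma.$$
We first check that
\begin{equation}\label{exp}
\Gamma(t)\le\gamma\exp\big((1+\kappa)(t-1)\big).
\end{equation}
We have $0<\kappa<1/3$, and $\gamma=3K+n-1>7$ by \eqref{K}. With $\tau=t-1\ge-1$,
$$\Gamma(t)=\gamma+(\gamma+K)\tau+(2K+1)\tau^2+K\tau^3.$$
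The exponential dominates its cubic Taylor polynomial. So the right side of \eqref{exp} exceeds the left by at least
$$\gamma\tau^2\left[\frac{(1+\kappa)^2}2-2\kappa-\frac1\gamma+\tau\Big(\frac{(1+\kappa)^3}6-\kappa\Big)\right].$$
The bracket increases with $\tau$. At $\tau=-1$ it equals
$$\frac13-\frac\kappa2-\frac{\kappa^3}6-\frac1\gamma>\frac16-\frac1{162}-\frac17>0.$$
This proves \eqref{exp}.

We need two more facts about the ball. The function $\om'^2-K\om$ vanishes at $z=1$. Its derivative $\om'(2\om''-K)$ is nonnegative by \eqref{abs} and \eqref{K}. Hence
\begin{equation}\label{omK}
\om'^2\le K\om.
\end{equation}
Also, since $k'/k=\om'/\om-m$, formulas \eqref{Rdef} and \eqref{R} give
\begin{equation}\label{Q1}
\frac R{f^2}=\om(2\zeta'-\zeta^2)-\frac{\om'^2}\om+\gamma+2m(1+\om')-m^2(\om+z)\le n.
\end{equation}

\begin{lemma}\label{b}
Put $\sigma=2\om\zeta'-2\om'^2/\om+2m\om'+zm^2+K$ and $b=I[f^2\sigma]$. Then
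$$2\om(\zeta b-b')=\sigma,\qquad 0\le b\le\zeta.$$
\end{lemma}

{\it Proof.} Using $\zeta=2\ell+m-\om'/\om$ and \eqref{der}, we find
$$\sigma=4\om\ell'+zm^2+K-2(zm)'.$$
Thus $\sigma$ is bounded, and the equation for $b$ follows from \eqref{I}. The function $(zm)'$ is increasing, and equals $K/2$ at $z=1$ by \eqref{K}. So $\sigma\ge0$, and $b\ge0$. Next, \eqref{Q1} and \eqref{der} give
$$2\om(\zeta^2-\zeta')-\sigma=2\gamma-K+2m-zm^2-\frac{2R}{f^2}\ge2\gamma-K-2n=5K-2>0.$$
By \eqref{I}, $b\le\zeta$. \hfill$\Box$

\begin{lemma}\label{axis}
For $t\ge0$ put $\eta_t=\max\{0,\,t\zeta+(t-1)b\}$, and for $t>0$ put
$$Q_t=\om\Big(2\eta_t'-\frac{\eta_t^2}{t^2}\Big)-t^2\frac{\om'^2}\om+\frac{\Gamma(t)}t+2m(1+t\om')-m^2\Big(\om+\frac zt\Big).$$
Then $Q_1=R/f^2$, and $Q_t>Q_1$ a.e.\ on $(0,1)$ if $t\ne1$.
\end{lemma}

{\it Proof.} The first statement is \eqref{Q1}. Where $\eta_t>0$, expand in $t-1$ using $1/t=1-(t-1)+(t-1)^2/t$. The first order terms cancel by the equation for $b$, and we get
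$$Q_t-Q_1=(t-1)^2\left[\frac{\om b(2t\zeta-b)}{t^2}+K-\frac{\om'^2}\om+\frac{1-zm^2}t\right].$$
Here $b\le2t\zeta$. For $t\ge1/2$ this follows from Lemma \ref{b}, and for $t<1/2$ it follows from $t\zeta>(1-t)b$. By \eqref{omK} and $zm^2<1$, the bracket is positive.

Where $\eta_t=0$ we have $t<1$, and $\eta_t'=0$ almost everywhere. Since $\om'\le0$, \eqref{der} gives $2m(1+t\om')\ge m^2\om$. Therefore
$$Q_t\ge\frac{\Gamma(t)}t-Kt^2-\frac1t=\gamma-Kt+t-2>n+2K-3>n\ge Q_1.\eqno\Box$$

{\it Proof of Theorem \ref{th2}.} Assume that $\prod_{i=1}^n(\la_{i+1}-\la_1)\ge\gamma^n$. Again it suffices to show that $\Om$ is a ball up to a set of capacity zero. The numbers
$$\tau_i=1+\frac1{1+\kappa}\log\frac{\la_{i+1}-\la_1}\gamma$$
have sum at least $n$. Choose $c\ge0$ so that the numbers $t_i=\max\{0,\tau_i-c\}$ have sum $n$, and put $\gamma_i=\Gamma(t_i)$. By \eqref{exp}, $\gamma_i\le\la_{i+1}-\la_1$ whenever $t_i>0$.

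Let $z=\sum t_i^2x_i^2$, extend $\om$ by $0$ for $z\ge1$, and put
$$D=\om(z)+\sum_it_ix_i^2.$$
This function is positive everywhere. We apply Lemma \ref{comp} with
$$\psi_i=\frac{\sqrt{t_i}\,x_i}{\sqrt D},\qquad h=\sqrt{\frac{\om}D},\qquad Z_i=x_i\eta_{t_i}(z).$$
Note that $\psi_i=0$ and $Z_i=0$ when $t_i=0$. For any vector field $Y$,
\begin{align*}
D\Big(|\na h|^2+\sum_i|\na\psi_i|^2\Big)&=|\na\sqrt\om|^2+n-\frac{|\na D|^2}{4D}\\
&\le|\na\sqrt\om|^2+n-Y\cdot\na D+D|Y|^2.
\end{align*}
Outside $E$ take $Y=0$. Since $\Gamma(t)/t\ge\gamma-K/4$, we get
$$DP\ge(\gamma-K/4)z-n>0.$$
In $E$ take $Y_i=m(z)t_ix_i$. With sums over the indices for which $t_i>0$,
\begin{gather*}
|\na\sqrt\om|^2=\sum t_i^2x_i^2\cdot t_i^2\frac{\om'^2}\om,\qquad Y\cdot\na D=\sum t_i^2x_i^2\cdot2m(1+t_i\om'),\\
D|Y|^2=\sum t_i^2x_i^2\cdot m^2\Big(\om+\frac z{t_i}\Big).
\end{gather*}
Therefore
$$DP\ge\om\Big(\sum_{i=1}^n\eta_{t_i}-\alpha^2\Big)-n+\sum_{t_i>0}t_i^2x_i^2Q_{t_i}.$$
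Since $\sum t_i=n$, we have $\sum\eta_{t_i}\ge n\zeta$. Dividing \eqref{ball} by $f^2$ gives $n(\om\zeta-1)-\alpha^2\om+zQ_1=0$. Hence, in $E$,
$$DP\ge\sum_{t_i>0}t_i^2x_i^2\,(Q_{t_i}-Q_1).$$
If some $t_i>1$, then Lemma \ref{axis} shows that $P>0$ almost everywhere, contrary to Lemma \ref{comp}. So all $t_i=1$. Then $z=|x|^2$, $h=\sqrt k$, $Z=\zeta x$ and $P\ge0$. By Lemma \ref{comp}, $\Om$ is a ball up to a set of capacity zero. This proves Theorem \ref{th2}. \hfill$\Box$

\section{Lower order Dirichlet eigenvalues of Schr\"odinger operators}

The same arguments apply to the problem
\begin{equation}\label{schr}
-\Delta u+qu=\la u\ \text{ in }\Om,\qquad u\in H^1_0(\Om).
\end{equation}

\begin{theorem}
Let $\Om\subset\R^n$ be a bounded domain and $0\le q\in L^\infty(\Om)$. The eigenvalues of \eqref{schr} satisfy \eqref{main2}, and for $n=2$ they satisfy \eqref{main1}. In either inequality, equality holds exactly when $q=0$ a.e.\ and $\Om$ is a ball up to a set of capacity zero.
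\end{theorem}

{\it Proof.} The left side of \eqref{gs} acquires the term $\int q\phi^2u^2$. The inequalities for $\psi_i$ in the proof of Lemma \ref{comp} are unchanged. The identity for $\int_E|\na(hu)+huZ|^2$ becomes an inequality in the required direction, because $q\ge0$. So Lemma \ref{comp} still holds. In its last case $u$ is a multiple of $U(|x|^2)$, which forces $q=0$.

The proof of Theorem \ref{th2} now gives \eqref{main2}, and in particular \eqref{ratio}, for \eqref{schr}. Applying \eqref{ratio} to two nodal domains of $u_2$ gives $\la_3/\la_2\le\beta^2/\alpha^2$. The proof of Theorem \ref{th1} then applies without change. \hfill$\Box$

\end{document}
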